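\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rk}{rk}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fra}{{\mathfrak a}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbP}{{\mathbb P}}
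\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}

\title{Counting commutative algebras over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that the number of commutative algebra structures on $\bbF_q^n$ is not a polynomial in $q$ when $n$ is large, and that every Frobenius eigenvalue eventually occurs, up to Tate twist, in the zeta function of their moduli space.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $B_n$ be the moduli space of commutative, associative, unital algebras of rank $n$ with an ordered basis. Its basic geometry is described by a theorem of Poonen \cite{Poo08}.
\begin{theorem}
The scheme $B_n$ is affine and of finite type over $\bbZ$, with geometrically connected fibres of dimension $\frac{2}{27} n^3 + O(n^{8/3})$. It is smooth if and only if $n \leq 3$, and it is reducible if $n \geq 8$.
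\end{theorem}
Counting the points of $B_n$ amounts to giving a mass formula for finite algebras:
\[ \frac{\# B_n(\bbF_q)}{\# \GL_n(\bbF_q)} = \sum_{\dim_{\bbF_q} A = n} \frac{1}{\# \operatorname{Aut} A}. \]
In small rank the count is a polynomial in $q$; for example, $\# B_2(\bbF_q) = q^2(q^2-1)$. Is this so in every rank? The corresponding question for the punctual Hilbert schemes of $n$ points in $\bbA^d$ is raised by Graffeo, Monavari, Moschetti and Ricolfi \cite{GMMR}, who show that their classes in the Grothendieck ring of complex varieties are polynomials in $[\bbA^1]$ for $n \leq 8$.

There is good reason to expect a negative answer. Jelisiejew \cite{Jel20} has shown that Hilbert schemes of points satisfy Vakil's form of Murphy's law \cite{Vak06} up to retraction, and Farkas, Pandharipande and Sammartano \cite{FPS} have found irrational components. However, such results concern individual pieces of the moduli space, and the contributions of different pieces to the point count may cancel. (This happens in a Grassmannian, whose matroid strata are arbitrarily complicated.) We prove that for $B_n$ nothing cancels completely.
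\begin{theorem}[Theorems \ref{thm_zeta} and \ref{thm_hodge}]\label{thm_intro}
\leavevmode
\begin{enumerate}
\item For all sufficiently large $n$, the function $p \mapsto \# B_n(\bbF_p)$ is not a polynomial. It does not become one on restriction to the large primes which split completely in any given number field.
\item Let $p$ be a prime, and let $\gamma$ be a reciprocal zero or pole of the zeta function of a variety over $\bbF_p$. For all sufficiently large $n$, there is an integer $i$ such that $p^i \gamma$ is a reciprocal zero or pole of the zeta function of $B_{n, \bbF_p}$.
\item Let $a \in \bbZ$. For all sufficiently large $n$, the Hodge--Deligne polynomial of $B_{n, \bbC}$ contains a monomial $u^i v^j$ with $i - j = a$.
\end{enumerate}
\end{theorem}
The same statements hold for the space of nilpotent algebras, or equivalently of local algebras. The mass of local algebras is a weighted sum, over all embedding dimensions, of point counts of strata of punctual Hilbert schemes. These counts therefore cannot all be polynomials either. There is no formal implication in the other direction, because of the further cancellation which may occur in the sum.

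The closest model for Theorem \ref{thm_intro} is the theorem of Belkale and Brosnan \cite{Bel03} on graph hypersurfaces. Like them, we finish by appealing to the universality of plane configurations, due to von Staudt and Mn\"ev \cite{Mne88}. In their setting one has an arbitrary graph in which to encode a configuration. Here there is only the integer $n$, and the main task is to produce more parameters from it.

We do this by fixed point arguments. First we reduce modulo the square of a cyclotomic polynomial $\Phi_m(q)$, with $m$ close to $n/2$, so that only algebras fixed by a non-split torus survive. (The relation between cyclotomic polynomials and non-split tori is the one that underlies the generic Sylow theory of Brou\'e and Malle \cite{Bro92}.) The resulting congruence allows us to separate algebras according to the dimensions of their cotangent space and socle, and then to isolate certain open subsets of Grassmannians of quadrics. These depend on two parameters. A second fixed point argument, modulo a prime $\ell$, reads a configuration from the base $\ell$ digits of the parameters.

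The paper is arranged as follows. In \S \ref{sec_counting} we introduce the ring of counting functions and recall the universality of configurations. The cyclotomic congruences, which are the heart of the proof, occupy \S \ref{sec_nilpotent}, and spaces of quadrics are treated in \S \ref{sec_quadrics}. In \S \ref{sec_main} we prove a general non-vanishing theorem, from which Theorem \ref{thm_intro} is deduced in \S \ref{sec_zeta} and \S \ref{sec_hodge}.

\subsection{Notation}
All algebras are commutative and associative. We write $\Phi_m = \Phi_m(q)$ for the $m^\text{th}$ cyclotomic polynomial, $\binom{a}{b}_q$ for the Gaussian binomial coefficient, $\Frob$ for the $q$-power Frobenius on $\overline{\bbF}_q$-points, and $[t^r]Y$ for the coefficient of $t^r$ in a power series $Y$. By Lang's theorem \cite{Lan56} we mean the surjectivity of $g \mapsto \Frob(g) g^{-1}$ on a connected algebraic group over $\bbF_q$.

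\section{Counting functions}\label{sec_counting}

If $X$ is a constructible subset of a scheme of finite type over $\bbZ$, we write $|X|$ for the function $q \mapsto \# X(\bbF_q)$ on the set of prime powers. The integral linear combinations of these functions form a ring $\cC$, which contains $\bbZ[q]$. We set $\cC_\bbQ = \cC \otimes \bbQ$. The ring $\cC$ is stable under the substitutions $q \mapsto q^f$, as one sees by applying Newton's identities to the symmetric powers of an affine scheme.
\begin{definition}
A \emph{functional} is a $\bbZ[q]$-linear map $\varphi : \cC \to \bbZ[q, q^{-1}]$.
\end{definition}
A functional extends uniquely to the ring obtained from $\cC_\bbQ$ by inverting $q$ and all the $\Phi_m$, and then takes values in $\bbQ(q)$. Examples will be given in \S \ref{sec_zeta} and \S \ref{sec_hodge}.

All of our congruences come from the following observation.
\begin{proposition}\label{prop_torus}
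Let $T \to O$ be a homomorphism of split tori over $\bbZ$, and let $\Lambda \subset X^\ast(T)$ be the image of $X^\ast(O)$. Let $X \subset O$ be a constructible subset which is stable under translation by $T$.
\begin{enumerate}
\item We have $|X| \in (q-1)^{\rk \Lambda} \cC$.
\item Suppose that a finite cyclic group $\langle \sigma \rangle$ acts compatibly on $T$ and $O$ by group automorphisms, preserving $X$. Then the average, over the generators $\tau$ of $\langle \sigma \rangle$, of the functions
\[ q \mapsto \# \{ x \in X(\overline{\bbF}_q) \mid \Frob x = \tau x \} \]
lies in $\det(q - \sigma \mid \Lambda) \, \cC_\bbQ$.
\end{enumerate}
\end{proposition}
\begin{proof}
The image $T'$ of $T$ is a split torus with character group $\Lambda$, and $X$ is the inverse image of a constructible subset $Y \subset O/T'$. By Lang's theorem, above each solution of $\Frob y = \tau y$ in $Y$ there are exactly $\det(q - \tau \mid \Lambda) = \det(q - \sigma \mid \Lambda)$ solutions in $X$. The case $\sigma = 1$ gives the first part.

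If $H$ is a subgroup of $\langle \sigma \rangle$, then the average over $h \in H$ of the number of solutions of $\Frob y = h y$ in $Y$ is the counting function of the image of $Y$ in $(O/T')/H$. By M\"obius inversion, the average over the generators lies in $\cC_\bbQ$. This gives the second part.
\end{proof}

The \emph{type} of an ordered tuple of lines in $\bbP^2$ records which pairs of lines coincide and which triples have a common point. Let $\cM_t \subset \cC$ be the $\bbZ[q]$-module spanned by the functions which count the tuples of a given type, with at most $t$ lines. Thus $\cM_0 = \bbZ[q]$.
\begin{proposition}\label{prop_mnev}
\leavevmode
\begin{enumerate}
\item Consider tuples consisting of $t$ lines and any fixed number of points in $\bbP^2(\bbF_q)$, subject to a Boolean combination of equalities between points and incidences between points and lines. The function which counts them lies in $\cM_t$.
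\item A functional which vanishes on every $\cM_t$ is zero.
\end{enumerate}
\end{proposition}
Compare \cite{Mne88, Bel03}.
\begin{proof}
Given the lines, divide the plane into cells according to the set of lines through each point. By inclusion--exclusion, the size of each cell is a polynomial in $q$ depending only on the type. The number of tuples of points with prescribed cells and prescribed equalities is a product of falling factorials of these sizes. This proves the first part.

For the second part, it is enough to show that $|\PGL_3| \cdot |X|$ lies in some $\cM_t$ when $X$ is affine. After adding variables, we can define $X$ by equations of the forms $a = 1$, $a + b = c$ and $ab = c$. Choose four points in general position, together with the six lines joining them. There are $|\PGL_3|$ choices, and each determines affine coordinates $(x, y)$. Represent each variable $a$ by the point $(a, a)$, that is, by a point of the diagonal not on the line at infinity.

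By repeatedly joining two distinct points or intersecting two distinct lines, we construct the lines $x = a$ and $y = a$, the points $(0, a)$, $(1, a)$ and $(b, c)$, and the lines $y = x + a$ and $y = ax$. Each new object is uniquely determined by two incidences, whatever the values of the variables. The equation $a + b = c$ (resp.\ $ab = c$) says that $(b, c)$ lies on $y = x + a$ (resp.\ $y = ax$), and $a = 1$ is an equality of points. The first part now applies.
\end{proof}

\section{Nilpotent algebras}\label{sec_nilpotent}

Let $N_n$ be the scheme of multiplication tables of nilpotent algebras on a fixed basis of $n$ elements. For a nilpotent algebra $A$ over a field, let $\soc A = \{ x \in A \mid xA = 0 \}$, and define
\[ e = \dim A/A^2, \quad s = \dim \soc A, \quad z = \dim (\soc A + A^2)/A^2. \]
These are constructible, $\GL_n$-invariant functions on $N_n$. A \emph{weight} is a function $\omega$ of $(e, s, z)$ with values in $\bbZ[q, P, R]$, where $P, R$ are indeterminates. We put
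\[ N_n[\omega] = \sum_{A \in N_n(\bbF_q)} \omega(A) \in \cC[P, R], \qquad |N_n|' = N_n[(-1)^s]. \]
We write $0_m$ for the $m$-dimensional algebra with zero multiplication, and $\omega^{+m}$ for the weight $A \mapsto \omega(A \oplus 0_m)$. Congruences between such sums are taken in $\cC_\bbQ[P, R]$.

Suppose that $n = r + km$. We divide the basis into $r$ vectors, spanning a space $V_0$, and $k$ blocks $(\epsilon_{i, \alpha})_{\alpha \in \bbZ/m}$, spanning spaces $V_1, \dots, V_k$. Let $\sigma \in \GL_n(\bbZ)$ fix $V_0$ and send $\epsilon_{i, \alpha}$ to $\epsilon_{i, \alpha+1}$. Put $\zeta = e^{2 \pi i/m}$ and $Q = q^m$. We call a table $A \in N_n(\overline{\bbF}_q)$ \emph{twisted} if $\Frob A = \sigma A$. We call it \emph{graded} if there is a non-zero vector $(a_1, \dots, a_k) \in \bbC^k$ such that the multiplication respects the grading
\[ \deg V_0 = 0, \qquad \deg \epsilon_{i, \alpha} = a_i \zeta^\alpha \]
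by the additive group $\bbC$.
\begin{proposition}\label{prop_twist}
Modulo $\Phi_m^k$, the function $N_n[\omega]$ is congruent to the sum of $\omega$ over the graded twisted tables.
\end{proposition}
\begin{proof}
Let $\tau$ generate $\langle \sigma \rangle$. By Lang's theorem for $\GL_n$, $N_n[\omega]$ equals the sum of $\omega$ over the solutions of $\Frob A = \tau A$. The set $S$ of non-zero structure constants of such a solution is $\sigma$-stable.

The multiplication tables with a given set $S$ form a split torus. The torus $T = \bbG_m^{km}$ which rescales the $\epsilon_{i, \alpha}$ acts on it by translations. The corresponding lattice $\Lambda_S \subset X^\ast(T) \cong \bbZ[\bbZ/m]^k$ is spanned by the characters by which $T$ acts on the constants in $S$. The polynomial $\det(q - \sigma \mid \Lambda_S)$ fails to be divisible by $\Phi_m^k$ if and only if $\zeta$ is an eigenvalue of $\sigma$ on $\Hom(X^\ast(T)/\Lambda_S, \bbC)$. This says exactly that the table is graded.

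Now average over $\tau$. By Proposition \ref{prop_torus}, applied for each $S$ and each value of $(e, s, z)$, the tables which are not graded contribute a multiple of $\Phi_m^k$. The contribution of the graded tables is independent of $\tau$. Indeed, the generators of $\langle \sigma \rangle$ are conjugate under the permutations $\alpha \mapsto j \alpha$, $j \in (\bbZ/m)^\times$, and these preserve the above criterion.
\end{proof}
We will use the following remark about a graded twisted table $A$.
\begin{itemize}
\item[$(\ast)$] Suppose that each $\epsilon_{i, \alpha}$, for a given $i$, spans a graded piece of $A$. Then no product of some $\epsilon_{i, \alpha}$ with a basis vector is a non-zero element of $V_i$.
\end{itemize}
For otherwise $\sigma$-stability of the set of non-zero constants would give $V_i \subset V_i A$, contrary to nilpotence.
\begin{proposition}\label{prop_one_block}
The following congruences hold modulo $\Phi_m$.
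\begin{enumerate}
\item If $m$ is odd, then $N_{r+m}[\omega] \equiv N_r[\omega^{+m}]$. In particular, $|N_{r+m}| \equiv |N_r|$ and $|N_{r+m}|' \equiv -|N_r|'$.
\item If $m$ is even, then $|N_{r+m}| \equiv |N_r|'$ and $|N_{r+m}|' \equiv |N_r|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $k = 1$. In a graded twisted table, $V_0$ is a subalgebra, defined by some $A \in N_r(\bbF_q)$. By $(\ast)$, we have $V_0 V_1 = 0$ and $V_1 V_1 \subset V_0$. If $m$ is odd, then $\zeta^\alpha + \zeta^\beta$ is never zero, so the table is $A \oplus 0_m$.

If $m$ is even, the remaining products are $y_\alpha = \epsilon_{1, \alpha} \epsilon_{1, \alpha + m/2}$. Associativity says that they lie in the socle of $A$. The twisting condition says that they are the Frobenius conjugates of an element $y_0 \in \soc A \otimes \bbF_{q^{m/2}}$. There are thus $q^{ms/2} \equiv (-1)^s$ choices, where $s = s(A)$. The socle of the resulting algebra has dimension $s$ or $s + m$, hence the same parity as $s$.
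\end{proof}

To treat two blocks, we use a particular weight $w$. For an algebra $A$ over $\bbF_q$, and for $P = q^a$, $R = q^b$, let $w(A; P, R)$ be the number of pairs of linear maps
\begin{equation}\label{eqn_pairs}
y : \bbF_q^b \to \soc A, \qquad \lambda : A/A^2 \to \bbF_q^a, \qquad \text{with } \lambda y = 0.
\end{equation}
Sorting by the rank of $\lambda$ on the socle, we find
\[ w = P^{e-z} R^{s-z} g_z, \qquad g_z = \sum_{j=0}^z \binom{z}{j}_q R^{z-j} \prod_{i=0}^{j-1} (P - q^i). \]
This formula defines $w$ as a weight. Let $F_n(P, R) = N_n[w]$, so that $F_n(1, 1) = |N_n|$.
\begin{proposition}\label{prop_g}
Let $d_z = g_{z+2m} - 2 g_m g_{z+m} + g_m^2 g_z$. For all $z \geq 0$, we have in $\bbZ[q, P, R]$:
\[ g_{z+m} \equiv g_m g_z \bmod (Q-1), \qquad d_z \equiv d_0 g_z \bmod (Q-1)^2. \]
\end{proposition}
\begin{proof}
By the $q$-binomial theorem,
\[ \Gamma(t) := \sum_{z \geq 0} \frac{g_z t^z}{(1-q) \cdots (1-q^z)} = \prod_{i \geq 0} \frac{1 - q^i t}{(1 - q^i P t)(1 - q^i R t)}. \]
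Thus $(1 - Pt)(1 - Rt) \Gamma(t) = (1-t) \Gamma(qt)$. With $g_{-1} = 0$, this gives
\begin{equation}\label{eqn_recurrence}
g_{z+1} - (P + R - q^z) g_z + PR(1 - q^z) g_{z-1} = 0 \qquad (z \geq 0).
\end{equation}
The last coefficient vanishes at $z = 0$, so a solution is determined for $z \geq 0$ by its value at $0$. Modulo $Q - 1$, the sequence $g_{z+m}$ is a solution, and this proves the first congruence.

Put $h_z = PR g_{z-1} - g_z$. Substituting $d$ for $g$ in the left hand side of (\ref{eqn_recurrence}) gives
\[ q^z (Q-1) \bigl( (Q+1) h_{z+2m} - 2 g_m h_{z+m} \bigr). \]
By the first congruence, this is divisible by $(Q-1)^2$. The second congruence follows.
\end{proof}
\begin{proposition}\label{prop_two_blocks}
Let $m \geq 5$ be prime. There are $c_1, c_2 \in \bbZ[q, P, R]$ such that for every $r \geq 0$,
\[ F_{r+2m} \equiv c_1 F_{r+m} + c_2 F_r + m (Q-1) \left( 2 (PR)^m P \frac{\partial F_r}{\partial P} + P^{2m} R \frac{\partial F_r}{\partial R} \right) \bmod \Phi_m^2. \]
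\end{proposition}
\begin{proof}
We apply Proposition \ref{prop_twist} with $k = 2$. Call the tables $A \oplus 0_{2m}$, with $A \in N_r(\bbF_q)$, \emph{trivial}. They contribute $N_r[w^{+2m}]$.

As in the proof of Proposition \ref{prop_one_block}, a twisted table which is graded by $(a_1, a_2) = (0, 1)$ is the direct sum of an arbitrary twisted table on $V_0 \oplus V_1$ and the zero algebra on $V_2$. By Lang's theorem, the non-trivial tables of this kind contribute $N_{r+m}[w^{+m}] - N_r[w^{+2m}]$. The same holds for $(1, 0)$. A table graded by two independent vectors is graded by both $(0,1)$ and $(1,0)$, so is trivial. Each non-trivial graded twisted table therefore determines the ratio $(a_1 : a_2)$.

Now take $(a_1, a_2) = (1, a)$ with $a \neq 0$. The subalgebra $V_0$ is given by some $A \in N_r(\bbF_q)$. Let $\mu = \langle \zeta \rangle$. If $a \notin \mu$, then $(\ast)$ applies to both blocks. The only possible products outside $A$ are then
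\[ V_1 V_2 \to V_0, \qquad V_1 V_1 \to V_2, \qquad V_2 V_2 \to V_1. \]
They require $a \in -\mu$, $a \in \mu + \mu$ and $a^{-1} \in \mu + \mu$, respectively. These three conditions and the condition $a \in \mu$ are mutually exclusive, because they give $a \equiv -1, 2, 1/2, 1$ modulo $1 - \zeta$, and $m \geq 5$. We consider the cases in turn.

\emph{The $m$ values $a \in \mu$.} We have $(V_1 + V_2)^2 = 0$, since $\zeta^\alpha + \zeta^\beta \notin \mu \cup \{ 0 \}$. A twisted table is the same as an $\bbF_Q$-linear action of $A$ on $\bbF_Q^2$. A non-zero action is given by one of the $Q + 1$ lines in $\bbF_Q^2$ and a non-zero $\bbF_q$-linear map $\lambda_0 : A/A^2 \to \bbF_Q$. The table is then a base change of
\[ A' = A \oplus \bbF_Q \oplus \bbF_Q, \qquad x \cdot (v_1, v_2) = (0, \lambda_0(x) v_1). \]
Here $A'/A'^2 = A/A^2 \oplus \bbF_Q$. The socle of $A'$ is the sum of $\soc A \cap \ker \lambda_0$ and the second copy of $\bbF_Q$, which lies in $A'^2$. Hence $w(A')$ is $(PR)^m$ times the number of pairs (\ref{eqn_pairs}) for $A$ with $\lambda_0 y = 0$. Summing this number over all $\lambda_0$, including zero, gives $w(A; QP, R)$. The total contribution is
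\begin{equation}\label{eqn_type_one}
m (Q+1) (PR)^m \bigl( F_r(QP, R) - F_r(P, R) \bigr).
\end{equation}

\emph{The $m$ values $a \in -\mu$.} Each $\epsilon_{1, \alpha}$ pairs with exactly one basis vector of $V_2$. Associativity says that the products lie in the socle of $A$, so a twisted table is given by an element of $\soc A \otimes \bbF_Q$. We view this as a linear map $y_0 : \bbF_Q \to \soc A$ by means of the trace. If $y_0 \neq 0$, the resulting algebra $A'$ satisfies
\[ \soc A' = \soc A, \qquad A'/A'^2 = A/(A^2 + \operatorname{im} y_0) \oplus \bbF_Q^2. \]
Hence $w(A')$ is $P^{2m}$ times the number of pairs (\ref{eqn_pairs}) for $A$ with $\lambda y_0 = 0$. The total contribution is
\begin{equation}\label{eqn_type_two}
m P^{2m} \bigl( F_r(P, QR) - F_r(P, R) \bigr).
\end{equation}

\emph{The $m(m+1)$ values with $a^{\pm 1} \in \mu + \mu$.} If $a = \zeta^\beta + \zeta^{\beta'}$, then the unordered pair $\{ \beta, \beta' \}$ is unique. The new products are $\epsilon_{1, \alpha + \beta} \epsilon_{1, \alpha + \beta'} = b_\alpha \epsilon_{2, \alpha}$, where the $b_\alpha$ are the conjugates of an element of $\bbF_Q^\times$. The table is the direct sum of $A$ and an algebra with $(e, s, z) = (m, m, 0)$. The other sign is symmetric, and the total contribution is $m(m+1)(Q-1)(PR)^m F_r$.

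Modulo $(Q-1)^2$, the terms (\ref{eqn_type_one}) and (\ref{eqn_type_two}) give the two derivatives in the statement. It remains to treat
\[ 2 N_{r+m}[w^{+m}] - N_r[w^{+2m}]. \]
By Proposition \ref{prop_g}, the weight $w^{+m} - g_m w$ is divisible by $Q - 1$. Applying Proposition \ref{prop_one_block} to the quotient gives
\[ N_{r+m}[w^{+m}] \equiv g_m F_{r+m} + N_r[w^{+2m} - g_m w^{+m}] \bmod \Phi_m^2. \]
The expression to be treated is therefore congruent to $2 g_m F_{r+m} + N_r[w^{+2m} - 2 g_m w^{+m}]$. By the second congruence of Proposition \ref{prop_g}, this is congruent to $2 g_m F_{r+m} + (d_0 - g_m^2) F_r$.
\end{proof}

Write $N_n(e, s, z) \subset N_n$ for the locus with given invariants.
\begin{proposition}\label{prop_separation}
Let $\varphi$ be a functional such that $\varphi(|N_n|) = 0$ for all $n \geq 0$. Then $\varphi(|N_n(e, s, z)|) = 0$ for all $n, e, s, z$.
\end{proposition}
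\begin{proof}
Apply $\varphi$ to the coefficients of $F_n$ and substitute $P = \exp x$, $R = \exp y$. This gives a power series $f_n$ in $x, y$ over $\bbQ[q, q^{-1}]$, without constant term. We claim that every $f_n$ is zero. If not, let $k \geq 1$ be the least degree which occurs in any of them. Write $f_n^{(j)}$ for the homogeneous part of degree $j$, and put $D = 2 \partial_x + \partial_y$.

Fix $r$, and let $m \geq 5$ be prime. Since $\Phi_m$ divides $Q - 1$ exactly once, the terms of degree $k - 1$ in Proposition \ref{prop_two_blocks} give $D f_r^{(k)} \equiv 0 \bmod \Phi_m$. This holds for infinitely many $m$, so $D f_r^{(k)} = 0$. Thus for every $r$ there is $\gamma_r \in \bbQ[q, q^{-1}]$ with
\[ f_r^{(k)} = \gamma_r (x - 2y)^k. \]
Now take the terms of degree $k$ in Proposition \ref{prop_two_blocks} and apply $D$. By what we have just shown, the terms coming from $F_{r+2m}$, $c_1 F_{r+m}$ and $c_2 F_r$ disappear. It follows that $\Phi_m$ divides
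\[ D^2 f_r^{(k+1)} + m D \bigl( 2(x+y) \partial_x + 2 x \partial_y \bigr) f_r^{(k)} = D^2 f_r^{(k+1)} - 2 k m \gamma_r (x - 2y)^{k-1}. \]
The exponents of $q$ in this expression are bounded independently of $m$, so it vanishes for all large primes $m$. Comparing two such primes gives $\gamma_r = 0$. As $r$ was arbitrary, this contradicts the choice of $k$, and the claim follows.

We finish by induction on $n$. An algebra $A$ with invariants $(e, s, z)$ has exactly $q^{z(s-z) + z(e-z)}$ decompositions $A' \oplus 0_z$. Indeed, one chooses a complement to $A^2 \cap \soc A$ in $\soc A$, and then a complement to it in $A$ which contains $A^2$. Hence
\[ q^{z(e+s-2z)} |N_n(e, s, z)| = \frac{|\GL_n|}{|\GL_z| \, |\GL_{n-z}|} \, |N_{n-z}(e-z, s-z, 0)|. \]
This settles the case $z > 0$. The identity $f_n = 0$ then reads $\sum_{e, s} \varphi(|N_n(e, s, 0)|) P^e R^s = 0$, which settles the case $z = 0$.
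\end{proof}

\section{Spaces of quadrics}\label{sec_quadrics}

Let $V$ be free of rank $e$. We write $W_{e, u}$ for the open subscheme of the Grassmannian which parametrizes the subspaces $I \subset \Sym^2 V$ of codimension $u$ such that $V \cdot I = \Sym^3 V$.
\begin{proposition}\label{prop_to_quadrics}
Let $\varphi$ be a functional such that $\varphi(|N_n|) = 0$ for all $n \geq 0$. Then $\varphi(|W_{e, u}|) = 0$ for all $e, u$.
\end{proposition}
\begin{proof}
Let $\frm$ be the maximal ideal of $\bbF_q[[x_1, \dots, x_e]]$. Let $H(c, h) \in \cC$ count the ideals $I \subset \frm^2$ such that the module $\frm^2/I$ has dimension $c$ and socle of dimension $h$. Put $n = e + c$. To give such an ideal and a basis of $\frm/I$ is to give a table $A \in N_n(\bbF_q)$ with $s - z = h$, together with $e$ elements lifting a basis of $A/A^2$. Hence
\[ |\GL_n| \, H(c, h) = |\GL_e| \, q^{ec} \sum_z |N_n(e, h + z, z)|, \]
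and $\varphi(H(c, h)) = 0$ by Proposition \ref{prop_separation}.

Let $K(u, g) \in \cC$ count the ideals $J \subset \frm^2$ with $\dim \frm^2/J = u$ and $\dim J/\frm J = g$. Counting in two ways the pairs $\frm J \subset I \subset J$ with $\dim J/I = j$ gives
\[ \sum_h \binom{h}{j}_q H(u + j, h) = \sum_g \binom{g}{j}_q K(u, g). \]
For fixed $u$, only finitely many $g$ occur. Descending induction on $j$ therefore shows that $\varphi(K(u, j)) = 0$ for all $j$.

Finally, $\frm J \subset \frm^3$, so $g \geq \binom{e+1}{2} - u$, with equality if and only if $\frm J = \frm^3$. In that case $J \supset \frm^3$, and $J \mapsto J/\frm^3$ is a bijection from the set of such ideals to $W_{e, u}(\bbF_q)$.
\end{proof}
\begin{proposition}\label{prop_quadrics}
Let $t \geq 1$, and let $\cT$ be a set of $3$-element subsets of $\{ 1, \dots, t \}$. Let $X_\cT$ be the space of $t$-tuples of distinct lines in $\bbP^2$ in which each triple in $\cT$ is concurrent. For every odd prime $\ell$, there are $e, u$ such that
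\[ |W_{e, u}| - (-1)^{\# \cT} |X_\cT| \in \cM_{t-1} + \fra \cC, \qquad \text{where } \fra = \bigl( \ell, (q-1)^{\ell-1} \bigr) \subset \bbZ[q]. \]
\end{proposition}
\begin{proof}
We use one block of variables for each $\tau \in \cT$, followed by one for each $j \in \{ 1, \dots, t \}$. We call these the point blocks and the line blocks. The $i^\text{th}$ block in this order has $D_i = \ell^{3^i}$ variables. We also write $D_\tau$ and $D_{(j)}$ for the sizes of the blocks attached to $\tau$ and $j$. Let $Y$ be the set of all these variables, and let $V$ be the direct sum of their span and a space $V_0$ of dimension $3$. Put
\[ e = \dim V, \qquad u = \sum_{\tau \in \cT} D_\tau + \sum_{j=1}^t \Bigl( 2 + \sum_{\tau \ni j} D_\tau \Bigr) D_{(j)}. \]
The torus $T = \bbG_m^Y$ acts on $W = W_{e, u}$. So does the group $C = \prod_i \bbZ/D_i$, each factor permuting one block cyclically. All congruences below are modulo $\fra \cC$.

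\emph{Reduction to fixed points.} Stratify $W$ by the set $S$ of non-zero Pl\"ucker coordinates. Each stratum lies in a torus on which $T$ acts by translations, with associated lattice $\Lambda_S \subset \bbZ^Y$. The strata with $\Lambda_S = 0$ make up the fixed locus $W^T$. Among the others, those which are not $C$-stable contribute a multiple of $\ell$ in total. Those with $\rk \Lambda_S \geq \ell - 1$ contribute multiples of $(q-1)^{\ell-1}$, by Proposition \ref{prop_torus}.

Consider a non-empty $C$-stable stratum with $\rk \Lambda_S < \ell - 1$. The $\ell$-group $C$ must act trivially on $\Lambda_S$, so every element of $\Lambda_S$ is constant on each block. A subspace $I$ in the stratum is therefore stable under the subtorus of $T$ on which the product of the coordinates in each block is $1$. Two characters of $T$ occurring in $\Sym^2 V$ differ in at most four coordinates, so they remain distinct on this subtorus. Hence $I$ is $T$-stable, and $\Lambda_S = 0$. We have shown that $|W| \equiv |W^T|$.

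A $T$-stable subspace has the form
\[ I = I_0 \oplus \bigoplus_{y \in Y} K_y \, y \oplus \langle yy' \mid yy' \notin G \rangle, \]
where $I_0 \subset \Sym^2 V_0$, $K_y \subset V_0$, and $G$ is a graph on $Y$, possibly with loops. The condition that $V \cdot I$ contain all cubic monomials in $Y$ says that $G$ has no loops and no triangles. The group $C$ permutes the loci on which $G$ and the codimensions of $I_0$ and the $K_y$ are fixed. We need only retain those for which these data are $C$-invariant.

\emph{The invariant data.} For such a locus, $K_y$ has constant codimension $k_i$ on the $i^\text{th}$ block. Two blocks are either completely joined in $G$, in which case we write $i \sim i'$, or not joined at all. The $i^\text{th}$ block contains $m_i D_i$ edges, for an integer $0 \leq m_i < D_i/2$. If $u_0 \leq 6$ is the codimension of $I_0$, then
\[ u = u_0 + \sum_i b_i D_i, \qquad b_i = k_i + m_i + \sum_{i' < i, \ i' \sim i} D_{i'} \leq D_i. \]
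We have $6 + \sum_{i' < i} D_{i'}^2 < D_i$, so $u$ determines $u_0$ and all the $b_i$. Thus
\begin{equation}\label{eqn_digits}
u_0 = 0, \qquad b_\tau = 1, \qquad b_{(j)} = 2 + \sum_{\tau \ni j} D_\tau.
\end{equation}
In particular $k_\tau \leq 1$, no two point blocks are joined, and no two line blocks are joined.

Since $I_0 = \Sym^2 V_0$, the only remaining condition for $V \cdot I = \Sym^3 V$ is that $K_y + K_{y'} = V_0$ for each edge $yy'$ of $G$. Let $L_y \subset \bbP^2$ be the zero locus of $K_y$, which is a point when $k_i = 1$ and a line when $k_i = 2$. The condition is that $L_y$ and $L_{y'}$ be disjoint for each edge.

\emph{Summation over the line blocks.} Fix invariant data, and let $\mathbf{p}$ be the tuple of points $L_y$ coming from the point blocks with $k_\tau = 1$. Call a function of $\mathbf{p}$ \emph{elementary} if it is given by an element of $\bbZ[q]$ which depends only on the equalities among the points. Once $\mathbf{p}$ is chosen, the line blocks can be filled independently. If $k_{(j)} \neq 2$, the number of ways to fill block $j$ is elementary, since at most inequalities between points are involved.

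Suppose that $k_{(j)} = 2$. Any two lines meet, so the locus is empty unless $m_{(j)} = 0$. The number of ways is then $n_j(\mathbf{p})^{D_{(j)}}$, where $n_j(\mathbf{p})$ is the number of lines which avoid the set $\Pi_j$ of points in the blocks joined to $j$. We have
\[ n_j(\mathbf{p}) = q^2 + q + 1 - (q+1) \# \Pi_j + \eta, \qquad \eta = \sum_{L \cap \Pi_j \neq \emptyset} \bigl( \#(L \cap \Pi_j) - 1 \bigr). \]
The integer $\eta$ depends only on the equalities and collinearities in $\mathbf{p}$. For any $f \in \bbZ[q]$ we have
\begin{equation}\label{eqn_power}
f(q)^{D_i} \equiv f(q^{D_i}) \equiv f(1) \bmod \fra.
\end{equation}
On each constructible set where $\# \Pi_j$ and $\eta$ are constant, we may therefore replace $n_j^{D_{(j)}}$ by $3 - 2 \# \Pi_j + \eta$. This differs from $n_j$ by an elementary function.

Multiply over $j$, expand, and sum over $\mathbf{p}$. By Proposition \ref{prop_mnev}, any term involving fewer than $t$ of the factors $n_j$ lies in $\cM_{t-1}$. Modulo $\cM_{t-1}$, we are thus left only with data for which every line block has $k_{(j)} = 2$ and $m_{(j)} = 0$. By (\ref{eqn_digits}), the blocks $\tau$ and $j$ are then joined exactly when $j \in \tau$. Every point block is joined to a line block and there are no triangles, so $m_\tau = 0$ and $k_\tau = 1$. There is therefore exactly one set of data left, and its graph is indeed free of loops and triangles.

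\emph{Summation over the point blocks.} The surviving term is
\[ \sum_{\mathbf{p}} \prod_{j=1}^t n_j(\mathbf{p}) = \sum_{L_1, \dots, L_t} \ \prod_{\tau \in \cT} \# \Bigl( \bbP^2(\bbF_q) - \bigcup_{j \in \tau} L_j \Bigr)^{D_\tau}. \]
The tuples with a repeated line contribute an element of $\cM_{t-1}$. The complement of three distinct lines has $q^2 - 2q$ points if they are concurrent, and $(q-1)^2$ points otherwise. By (\ref{eqn_power}), the corresponding factor may be replaced by $-1$ or $0$, respectively. What remains is $(-1)^{\# \cT} |X_\cT|$.
\end{proof}

\section{Commutative algebras}\label{sec_main}

We can now prove the general form of our result.
\begin{theorem}\label{thm_main}
Let $\varphi$ be a non-zero functional. Then $\varphi(|N_n|) \neq 0$ and $\varphi(|B_n|) \neq 0$ for all sufficiently large $n$.
\end{theorem}
We first relate $B_n$ to $N_n$. Define
\[ \cL_1(q, t) = \sum_{n \geq 0} \frac{|N_n|}{|\GL_n|} t^{n+1}, \qquad \cL_f(q, t) = \cL_1(q^f, t^f), \]
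and define $\cL'_f$ in the same way using $|N_n|'$. A finite $\bbF_q$-algebra is uniquely a product of local algebras. A local algebra with residue field of degree $f$ is the sum of its unique coefficient field and its maximal ideal, and there are $f$ identifications of that field with $\bbF_{q^f}$. It follows that
\begin{equation}\label{eqn_exp}
\sum_{n \geq 0} \frac{|B_n|}{|\GL_n|} t^n = \exp \sum_{f \geq 1} \frac{\cL_f}{f}.
\end{equation}

Let $U_f, U'_f$ ($f \geq 1$) be indeterminates of degree $f$, and consider power series in them over $\bbQ$, with the topology defined by the degree. If $G$ is such a series, we write $G(\cL)$ for the result of substituting $\cL_f, \cL'_f$ for $U_f, U'_f$. The coefficient $[t^r] G(\cL)$ depends only on the terms of $G$ of degree at most $r$. Define derivations
\[ H_f = f \Bigl( U_f \frac{\partial}{\partial U_f} - U'_f \frac{\partial}{\partial U'_f} \Bigr), \qquad S_f = f \Bigl( U'_f \frac{\partial}{\partial U_f} + U_f \frac{\partial}{\partial U'_f} \Bigr), \]
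and for $\theta \in \widehat{\bbZ}$ put
\[ \delta_\theta = \sum_{f \,:\, \theta \in f \widehat{\bbZ}, \ \theta \notin 2f \widehat{\bbZ}} H_f + \sum_{f \,:\, \theta \in 2f \widehat{\bbZ}} S_f. \]
These operators preserve degrees, and $\delta_\theta$ depends continuously on $\theta$. Let $\cO_m$ be the ring obtained from $\cC_\bbQ$ by inverting $q$ and the $\Phi_i$ with $i \neq m$.
\begin{proposition}\label{prop_residue}
If $0 \leq r < m$, then for every $G$ we have
\[ m (q^m - 1) \, [t^{m+r}] G(\cL) \equiv [t^r] (\delta_m G)(\cL) \bmod \Phi_m \cO_m. \]
\end{proposition}
\begin{proof}
Consider the series $\sum y_n t^n$ such that $y_n \in \cO_m$ for $n < m$ and $(q^m - 1) y_n \in \cO_m$ for $n < 2m$. They form a ring containing the $\cL_f$ and $\cL'_f$. The map
\[ \sum y_n t^n \mapsto \sum_{n < m} m (q^m - 1) y_{m+n} t^n \]
is a derivation from this ring to $(\cO_m/\Phi_m)[t]/(t^m)$. It is therefore enough to treat $G = U_f$ and $G = U'_f$.

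Both sides then vanish unless $m = f m'$ and $r = f(j+1)$, with $0 \leq j < m'$. In that case $\Phi_m(q)$ divides $\Phi_{m'}(q^f)$. We have
\[ \frac{|\GL_{m'+j}|}{q^{m'} - 1} = q^{m'j} \binom{m'+j}{j}_q |\GL_j| \prod_{i=1}^{m'-1} (q^{m'} - q^i) \equiv m' |\GL_j| \bmod \Phi_{m'}. \]
The result follows from this and Proposition \ref{prop_one_block}, on replacing $q$ by $q^f$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose first that $\varphi(|N_n|) = 0$ for all $n$. We show by induction on $t$ that $\varphi(\cM_t) = 0$. This is clear for $t = 0$, since $|N_0| = 1$. For $t \geq 1$, Propositions \ref{prop_to_quadrics} and \ref{prop_quadrics} show that $\varphi(|X_\cT|)$ lies in the ideal $(\ell, (q-1)^{\ell-1})$ of $\bbZ[q, q^{-1}]$ for every odd prime $\ell$. Hence it is zero. By inclusion--exclusion over $\cT$, the functions $|X_\cT|$ span $\cM_t$ modulo $\cM_{t-1}$. This completes the induction, and Proposition \ref{prop_mnev} gives $\varphi = 0$, a contradiction.

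Thus $\varphi(|N_r|) \neq 0$ for some $r$. This Laurent polynomial is divisible by only finitely many $\Phi_m$, so Proposition \ref{prop_one_block} gives $\varphi(|N_{r+m}|) \neq 0$ for all large odd $m$. Repeating the argument with one of these values $r + m$ in place of $r$ covers the other parity. This proves the assertion about $N_n$.

Now suppose that $\varphi(|B_{n_i}|) = 0$ for a sequence $n_i \to \infty$. We can assume that $n_i$ converges in $\widehat{\bbZ}$, say to $\nu$. Call a pair $(G, r)$ \emph{null} if $\varphi([t^r] G(\cL)) = 0$. Put $Z = \exp \sum_f U_f/f$. By (\ref{eqn_exp}), the pairs $(Z, n_i)$ are null. Since $\varphi(\cO_m)$ consists of rational functions with denominator prime to $\Phi_m$, Proposition \ref{prop_residue} has the following consequence.
\begin{itemize}
\item[$(\ast\ast)$] Let $m_i \to \infty$ be integers which converge to $\theta$ in $\widehat{\bbZ}$, and let $G_i \to G$. If each $(G_i, r + m_i)$ is null, then $(\delta_\theta G, r)$ is null.
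\end{itemize}
We claim that $(\delta_{\theta_k} \cdots \delta_{\theta_1} Z, r)$ is null whenever $k \geq 1$ and $r + \theta_1 + \dots + \theta_k = \nu$. For $k = 1$, apply $(\ast\ast)$ with $m_i = n_i - r$. For $k > 1$, choose integers $m_i \to \infty$ converging to $\theta_k$, and take
\[ G_i = \delta_{\theta_{k-1}} \cdots \delta_{\theta_2} \, \delta_{\theta_1 + \theta_k - m_i} Z. \]
Then $(G_i, r + m_i)$ is null by induction, and $(\ast\ast)$ proves the claim.

Say that the word $\delta_{\theta_k} \cdots \delta_{\theta_1}$ has the parity of $\theta_1 + \dots + \theta_k$, and let $\cD^0$, $\cD^1$ be the $\bbQ$-spans of the even and odd words, including the empty word. Fix $r \geq 1$, and choose $j \in \{ 2, 3 \}$ with $j \equiv \nu - r \bmod 2$. Every element of $\widehat{\bbZ}$ with the parity of $j$ is a sum of $j$ units, and $\delta_\theta = H_1$ when $\theta$ is a unit. The claim therefore shows that $(\Delta H_1^j Z, r)$ is null for every $\Delta \in \cD^0$.

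Next, $H_f \in \cD^{f \bmod 2}$ and $S_f \in \cD^0$ for all $f$. This follows by induction on $f$ from the identities
\[ \delta_f = H_f + \sum_{\substack{d \mid f, \ d < f \\ f/d \text{ odd}}} H_d + \sum_{\substack{d \mid f \\ f/d \text{ even}}} S_d, \qquad [H_f, [H_f, \delta_0]] = 4 f^2 S_f. \]
In particular, $\cD^0$ contains every polynomial in the operators $H_f^2$. The operator $H_f^2$ multiplies the monomial $\prod U_d^{a_d}$ by $f^2 a_f^2$, so these operators distinguish all the monomials of $H_1^j Z$. The monomial $U_1$ occurs there with coefficient $1$. We can thus choose $\Delta \in \cD^0$ so that $\Delta H_1^j Z$ agrees with $U_1$ in degrees at most $r$.

It follows that $(U_1, r)$ is null, that is, $\varphi(|N_{r-1}|) = 0$. This holds for every $r \geq 1$, which contradicts the assertion about $N_n$.
\end{proof}

\section{Application to zeta functions}\label{sec_zeta}

Fix a prime $p$. By the rationality of the zeta function, for each $f \in \cC$ there are unique integers $c_\gamma(f)$, indexed by $\gamma \in \bbC^\times$ and almost all zero, such that
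\[ f(p^k) = \sum_\gamma c_\gamma(f) \gamma^k \qquad (k \geq 1). \]
If $f = |X|$, then $c_\gamma(f)$ is non-zero exactly when $\gamma$ is a reciprocal zero or pole of the zeta function of $X_{\bbF_p}$.
\begin{theorem}\label{thm_zeta}
Let $\gamma$ be a reciprocal zero or pole of the zeta function of a variety $X$ over $\bbF_p$. For all sufficiently large $n$, the zeta functions of $B_{n, \bbF_p}$ and $N_{n, \bbF_p}$ each have a reciprocal zero or pole in $p^\bbZ \gamma$.
\end{theorem}
\begin{proof}
The formula $\varphi(f) = \sum_{i \in \bbZ} c_{p^i \gamma}(f) q^i$ defines a functional. It is non-zero on $|X|$, where we regard $X$ as a scheme of finite type over $\bbZ$. Now apply Theorem \ref{thm_main}.
\end{proof}
For example, take $\gamma$ to be a Frobenius eigenvalue of an elliptic curve, so that $|\gamma| = \sqrt{p}$. We find that for large $n$, the numbers $\# B_n(\bbF_q)$ are not given by a polynomial even when $q$ runs over the powers of the single prime $p$.

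\section{Application to Hodge numbers}\label{sec_hodge}

The Hodge--Deligne polynomial of a complex variety $X$ is
\[ E(X; u, v) = \sum_{i, j, k} (-1)^k h^{i, j}(H^k_c(X)) u^i v^j. \]
We use a theorem of Katz \cite[Theorem 6.1.2]{Kat08}. It says that two virtual complex varieties have the same Hodge--Deligne polynomial if they admit models over a finitely generated subring $A \subset \bbC$ which have the same number of points for every homomorphism from $A$ to a finite field. Consequently $|X| \mapsto E(X_\bbC; u, v)$ defines a ring homomorphism $E : \cC \to \bbZ[u, v]$, with $E(q) = uv$.
\begin{theorem}\label{thm_hodge}
Let $X_n$ denote either $B_n$ or $N_n$.
\begin{enumerate}
\item Let $a \in \bbZ$. For all sufficiently large $n$, the polynomial $E(X_{n, \bbC}; u, v)$ contains a monomial $u^i v^j$ with $i - j = a$.
\item For all sufficiently large $n$, the class of $X_{n, \bbC}$ in the Grothendieck ring of complex varieties is not a polynomial in $[\bbA^1]$. Moreover, there do not exist a number field $K$ and a polynomial $h \in \bbQ[q]$ such that $\# X_n(\bbF_p) = h(p)$ for all but finitely many primes $p$ which split completely in $K$.
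\end{enumerate}
\end{theorem}
\begin{proof}
Let $\varphi(f) = \sum_j e_{j+a, j}(f) q^j$, where $e_{i, j}(f)$ is the coefficient of $u^i v^j$ in $E(f)$. This is a functional. It is non-zero on an integral model of the $|a|^\text{th}$ power of an elliptic curve over $\bbQ$. The first part follows from Theorem \ref{thm_main}.

Taking $a = 1$, we see that for large $n$, $E(X_{n, \bbC}; u, v)$ is not a polynomial in $uv$. This gives the assertion about the Grothendieck ring.

Suppose that $K$ and $h$ exist for such an $n$. We may enlarge $K$ so that it is Galois over $\bbQ$, and choose an integer $b \geq 1$ with $bh \in \bbZ[q]$. Consider the virtual representation
\[ b \sum_k (-1)^k H^k_c(X_{n, \overline{\bbQ}}, \bbQ_l) - (bh)(\bbQ_l(-1)) \]
of the absolute Galois group of $K$. By the Lefschetz trace formula, its character vanishes on geometric Frobenius at almost all primes of degree one. By the Chebotarev density theorem, it vanishes identically. Thus $b \, \# X_n(\bbF) = b \, h(\# \bbF)$ for every finite field $\bbF$ over $\cO_K[1/M]$, for a suitable $M \geq 1$. Katz's theorem now gives $E(X_{n, \bbC}; u, v) = h(uv)$, a contradiction.
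\end{proof}
\begin{remark}
\leavevmode
\begin{enumerate}
\item Taking $K$ to be a cyclotomic field shows that for large $n$, the function $p \mapsto \# B_n(\bbF_p)$ is not polynomial on residue classes.
\item We have not determined the least $n$ for which $|B_n|$ fails to be a polynomial. The ranks used in the proof are enormous, because of the rapid growth of the blocks in Proposition \ref{prop_quadrics}.
\end{enumerate}
\end{remark}

\end{document}
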